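\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Sk{\mathcal{S}}
\def\F{\mathcal{F}}

\begin{document}

\title[Skein modules of non-Haken manifolds]
{On the Kauffman Bracket Skein Module of a Non-Haken Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Kauffman bracket skein module of a closed oriented $3$-manifold $M$ is a
module over $\Z[A,A^{-1}]$ spanned by the framed links in $M$. We show that it
is finitely generated whenever $M$ is irreducible and contains no two-sided
incompressible surface, as conjectured by Detcherry, Kalfagianni and Sikora.
The proof expresses high cablings in terms of lower ones. As a corollary, the
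generic dimension of the skein module of such a manifold is the number of its
$SL_2(\C)$-characters, provided that the character scheme is reduced.
\end{abstract}

\maketitle

\section{Introduction}

A central problem of quantum topology is to explain what the Kauffman bracket
knows about the geometry of a $3$-manifold. Dasbach and Lin \cite{DL} computed
the extreme coefficients of the bracket of the cablings of an alternating knot
from its checkerboard graphs, and bounded the hyperbolic volume by them. The
whole head and tail of the colored Jones polynomial were constructed in
\cite{Ar,GL}, and Futer, Kalfagianni and Purcell \cite{FKP} traced the volume
bounds to essential surfaces. These results and the Slope Conjecture \cite{Ga}
suggest that what survives in high cablings comes from essential surfaces.

For closed manifolds this expectation has a precise form. Call a closed,
connected, oriented $3$-manifold \emph{small} if it is irreducible and contains
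no two-sided incompressible surface. Following questions of Przytycki
\cite[Problem 1.92]{Ki}, Detcherry, Kalfagianni and Sikora \cite{DKS1,DKS2}
conjectured that the skein module of a small manifold is finitely generated over
$\Z[A,A^{-1}]$. This was known for lens spaces \cite{HP}, for Seifert manifolds
\cite{DKS2}, and for families of Dehn fillings such as those of the figure-eight
knot \cite{DKS1}. Over the field $\Q(A)$ the skein module of \emph{every} closed
manifold is finite dimensional, by a theorem of Gunningham, Jordan and Safronov
\cite{GJS}; see also \cite{BD,JoR}. That theorem does not control denominators,
and so it does not allow one to set $A=-1$, where the skein module becomes the
ring of $SL_2(\C)$-characters.

We prove the conjecture for all small manifolds (Theorem \ref{main}). In
particular their skein modules can be compared with their character varieties
(Theorem \ref{dim}). We do not address the converse, or the question of torsion.

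The proof has an algebraic and a topological part. There is a compact space $P$
of weighted surfaces in $M$, possibly with holes, with the following property.
If a link can be made to meet each $V\in P$ very little, continuously in $V$,
then it is a linear combination of short links. This is shown in Section
\ref{sec:short}. In Sections \ref{sec:slides}--\ref{sec:main} we construct one
isotopy of a Heegaard surface after which each of finitely many given curves on
it can avoid most of any $V\in P$. The isotopy imitates a procedure that
normalizes and compresses a surface. The difficulty is that it may not depend on
the surface.

The procedure builds on the normal surface theory of Kneser and Haken, on
Dunwoody's patterns \cite{Du}, and on least weight arguments in the style of
Floyd and Oertel \cite{FO}. Deducing finite generation from a condition in every
direction of a compact space is an idea of Bieri and Strebel \cite{BS}.

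\section{Background}

The skein module $\Sk(M)$ is the $\Z[A,A^{-1}]$-module spanned by the isotopy
classes of framed links in $M$, including the empty link, subject to the
Kauffman relations. A crossing equals $A$ times its $A$-splicing plus $A^{-1}$
times its $B$-splicing, and a trivial circle equals $-A^2-A^{-2}$.

Let $M$ be small. By \cite{HP} we may assume that it is neither $S^3$ nor a lens
space. We use three results from $3$-manifold topology.
\begin{enumerate}
\item[(T1)] $M$ has a triangulation with one vertex in which the only normal
sphere is the vertex link \cite{JR}. We fix such a triangulation.
\item[(T2)] A measured lamination in $M$ is a finite disjoint union of
exceptional minimal laminations and of product or twisted families of compact
leaves \cite{MS}.
\item[(T3)] Suppose that an exceptional minimal measured lamination in a closed
irreducible manifold has irreducible complement, and that its boundary leaves
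are incompressible and end-incompressible in the complement. Then it is fully
carried by an essential branched surface \cite{GO}. This branched surface carries
a surface with positive weights, so the manifold is Haken \cite{FO}.
\end{enumerate}

Let $\Gamma\subset Y$ be the $1$- and $2$-skeleton, with edges of length $1$. Let
$H\subset N$ be their regular neighborhoods. Thus $N$ is the handlebody $H$
together with a slab $f\times[-1,1]$ for each face $f$. The map $\rho:N\to Y$
collapses $H$ onto $\Gamma$ and each slab onto its face. Let
$\F_r\subset\Sk(M)$ be the span of the links in $H$ whose projection to $\Gamma$
has length at most $r$. The union of the $\F_r$ is $\Sk(M)$.

\begin{lem}\label{monomials}
There are a constant $C_0$ and simple closed curves $Z_1,\dots,Z_m$ on $\partial H$
with the following property. Place the $Z_i$ on parallel copies of $\partial H$.
Then $\F_r$ lies in the span of the cablings $Z_1^{n_1}\cdots Z_m^{n_m}$ with
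$\sum n_i\leq C_0r$.
\end{lem}

\begin{proof}
This is the finite generation of skein algebras \cite{Bu,AF}. Write $H$ as the
product of a planar surface with an interval, and choose an ideal triangulation
of that surface. A link of length $r$ is a combination of multicurves with $O(r)$
intersections with the triangulation. Normal coordinates of multicurves form a
finitely generated monoid; let the $Z_i$ be generators. The product of two
multicurves is a unit times the multicurve with the sum of their coordinates,
plus terms with fewer intersections. Induction finishes the proof.
\end{proof}

\begin{df}
A \emph{frame} is a finite $2$-complex in $M$ whose complement consists of open
balls, with a piecewise linear length measure, possibly degenerate, on each edge.
A \emph{foam} assigns to each face a measure on a family of non-crossing arcs,
recorded by their endpoints. The endpoints must be distributed with a density
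$a\leq1$ with respect to length.

A \emph{chord} is any pair of boundary points of a face. Its \emph{weight} is the
measure of the arcs separating them. A \emph{chain} is a finite path of chords,
and its weight is the sum of their weights.
\end{df}

Densities from different faces need not agree along an edge. Nevertheless a foam
determines a measured surface. Its \emph{points} are the pairs $(t,r)$, with $t$
a position on an edge and $r\in[-1,1]$, and they carry the measure $dt\,dr/2$.
In each face we pair the points as follows. If $|r|<a(t)$ and the arc at $t$ ends
at $t'$, then $(t,r)$ is paired with $(t',r\,a(t')/a(t))$. Otherwise it is paired
with $(t,-r)$, and we speak of a \emph{fold}. These pairings preserve the measure.

Take a disk for each point and a band for each pair. The boundary curves of the
result run along the $3$-cells. Cap off the closed ones. The connected surfaces
so obtained are the \emph{components} of the foam. Finite objects, such as closed
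curves or compact components, are measured by choosing one point in each. We
ignore sets of measure zero.

The return map along a closed sequence of faces is piecewise monotone and
preserves the measure. Hence, at almost every position that it fixes, it
preserves the direction of the edge and fixes $r$. So a component is a copy of a
two-sided surface in $M$, or the double of one along its boundary. It is
orientable, and its compact parts can be perturbed to be embedded.

Every frame has a neighborhood and a collapse $\rho$ as above. Suppose that a
second frame has been isotoped into this neighborhood so that $\rho$ is
\emph{cellular} on it. By this we mean that edges map into the $1$-skeleton, and
that each face is divided into cells, each mapping homeomorphically onto a face
or linearly into an edge. We call this a \emph{move}. Lengths, points and
pairings pull back under a move. A path that meets a fold retraces its positions,
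so the pullback is again a foam. In the same way a foam induces a family of
curves on any cellular surface. We call these curves its \emph{leaves}.

\begin{lem}\label{cut}
Let $p,q$ be boundary points of a cellular disk. The measure of the leaves
separating $p$ from $q$ is the infimum of the weights of the chains from $p$ to
$q$ in the disk.
\end{lem}

\begin{proof}
Every such leaf crosses every such chain. Conversely, let $g(t)$ be the infimum
for chains from $p$ to $t$. Then $g$ is Lipschitz on the edges, $|g'|\leq a$ for
the density of each adjacent cell, and $g$ has the same value at both ends of an
arc. By change of variables the arcs preserve $|g'|\,dt$. So the points with
$|r|<|g'(t)|$ form a union of leaves without folds, and $g$ is constant on each
of them. Almost every $y\in(0,g(q))$ is attained finitely often on the edges, and
an odd number of times on a boundary path from $p$ to $q$. Hence a leaf at level
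$y$ separates $p$ from $q$. Integrate over $y$.
\end{proof}

\section{Short links}\label{sec:short}

Parametrize the boundary of each face of $Y$ by $[0,3]$. Let $P$ be the space of
all $V=(h_f)$, where each $h_f:[0,3]\to[0,\infty)$ is $1$-Lipschitz and vanishes
at both ends. It is compact in the uniform topology. We regard $V$ as a foam: its
arcs join the ends of the components of $\{h_f>y\}$, with the measure $dy$. The
weight of a chord is
$$d_V(t,t')=h_f(t)+h_f(t')-2\min_{[t,t']}h_f .$$

Model the face on the triangle $0\leq z\leq\min(t,3-t)$ with its two upper sides
collapsed, and put $\hat h_f(t,z)=\min_{[t-z,t+z]}h_f$. For a piecewise linear
curve $L$ in $N$, let $|L|_V$ be the length of $\rho(L\cap H)$ plus the total
variation of the functions $\hat h_f$ along the rest of $L$. A path through a
slab from $t$ to $t'$ contributes at least $d_V(t,t')$, with equality for the
path made of two segments of slopes $\pm1$.

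The number $|L|_V$ is upper semicontinuous in $(L,V)$ if the number of segments
of $L$ is bounded. Indeed, on a short segment with $z>0$ the function $\hat h_f$
is the minimum of two monotone functions, so its variation is continuous. Near
$z=0$ we have $|d\hat h_f|\leq|dt|+|dz|$.

\begin{lem}\label{descent}
Let $L_q$ be a continuous family of framed links in $N$, with a bounded number of
segments, where $q$ runs through a simplex $\Delta$. Let $\pi:P\to\Delta$ be
continuous. Suppose that $|L_q|_V\leq r$ whenever $q$ is within some fixed
positive distance of $\pi(V)$. Then the common class of the $L_q$ lies in
$\F_{2r+8}$.
\end{lem}

\begin{proof}
For each $q$ choose slightly smaller slabs whose sides are transverse to $L_q$.
Let $E_q$ be the free module spanned by the crossingless matchings, within these
slabs, of the points where $L_q$ meets their sides. Together with the part of
$L_q$ outside, a matching $\beta$ gives a link, so $E_q$ maps to $\Sk(M)$.
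Project the outside part to $\Gamma$ and put
$$|\beta|_V=(\text{length of the outside part})+\sum_{\{t,t'\}\in\beta}d_V(t,t').$$
Splicing the crossings in the slabs gives an element $v_q\in E_q$. Splicings do
not change total variations. So, if the smaller slabs are close enough to the
full ones, every $\beta$ in $v_q$ satisfies $|\beta|_V\leq|L_q|_V+1$ for all $V$.

Transversality persists near $q$. Triangulate $\Delta$ so finely that the open
star of each vertex $i$ lies in a small neighborhood of some $q_i$, and write
$E_i,v_i$ for the data at $q_i$. Order the vertices so that the slabs increase.
For adjacent $i<j$, adding the tangle between the slabs gives a map $E_i\to E_j$.
These maps compose correctly, take $v_i$ to $v_j$, and commute with the maps to
$\Sk(M)$. Let $n=\dim\Delta$. If the neighborhoods are small enough, the maps
raise $|\cdot|_V$ by less than $1/(n+1)$.

Form the chain complex $C_j=\bigoplus E_{i_0}$, summed over the simplices
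$i_0<\dots<i_j$, with the usual alternating differential. It maps to $\Sk(M)$ in
degree $0$. Call a basis element $\beta$ of $C_j$ \emph{short at $V$} if
$$|\beta|_V<r+4-\frac{j}{n+1}.$$
This is an open condition, and the short elements span a subcomplex. We obtain a
complex $\mathcal C$ of sheaves on $P$. Over the preimage of the open star of a
simplex, take the element $v_{i_0}$ in the summand of that simplex. With the
usual signs these sections form a \v Cech cocycle of total degree $0$. Its image
in $\Sk(M)$ is the class of the $L_q$.

Only finitely many positions occur in all the matchings. They make each face a
polygon. Let $P'$ be the space of measured systems of disjoint arcs joining
distinct sides of these polygons, with no more weight on a side than its length.
Spreading the weight evenly along the sides gives a continuous map $P'\to P$. We
pull $\mathcal C$ back to $P'$.

For any triangulation of the polygons, the weights of the sides and diagonals
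identify $P'$ with a convex polytope. Given $\beta$, choose a triangulation that
contains its chords. Then $|\beta|_V$ is an affine function, so the closed set
$P_\beta\subset P'$ where $\beta$ is not short is empty or contractible. The
summand of $\mathcal C$ belonging to $\beta$ has cohomology $H^*(P',P_\beta)$.
This vanishes unless $P_\beta$ is empty, and then it is free of rank one in
degree $0$. So the hypercohomology of $\mathcal C$ is computed by the elements
that are short on all of $P'$, and our class is a combination of them.

Let $\beta$ be such an element. For a point $o$ on the boundary circle of a face,
the arcs joining points at equal distance from $o$ give an element of $P'$. On
average over $o$, a chord has weight at least half the distance between its ends
along the circle. Pushing each arc of $\beta$ into $H$ the shorter way around
therefore gives a link of length at most $2(r+4)$.
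\end{proof}

\section{Slides}\label{sec:slides}

A \emph{state} is a foam together with a measurable set of \emph{active}
components. After a move, the components lying over active ones are active. We
will sometimes \emph{discard} components, that is, declare them inactive. We only
discard spheres whose number of points has a bound independent of the state.

Let $\chi$ be the Euler characteristic of the active surface: the measure of the
points, minus that of the pairs, plus that of the caps. Put
$$c=-\chi+2\,(\text{measure of the spheres})
+\tfrac12(\text{measure of the other compact components}).$$
A measured family of noncompact surfaces has $\chi\leq0$, because its $\ell^2$-Betti
numbers in degrees $0$ and $2$ vanish \cite{Gab}. Hence $c\geq0$ for every union
of components.

Choose numbers $a_e>1$ for the edges of $\Gamma$, linearly independent over $\Q$.
The \emph{weight} $w$ of a surface counts its points on the edge $e$ with the
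factor $a_e$. Points on auxiliary edges have no weight. For constants $K\geq k>0$
put
$$W=Kc+w,\qquad W^k=W-\int_{\text{spheres}}\min(w,k).$$

\begin{lem}\label{surgery}
Consider a locally finite family of disjoint closed curves, of finite measure, on
a measured surface. Cut along each curve $\ell$ and attach two caps of weight
$d(\ell)\leq k/4$. Suppose that each compact planar piece $E$ between the curves,
with boundary $\ell_0,\dots,\ell_j$ in any order, satisfies
\begin{equation}\label{planar}
d(\ell_0)\leq w(E)+d(\ell_1)+\dots+d(\ell_j).
\end{equation}
Then the new value of $W^k$ is at most the old value of $W$.

Suppose in addition that the surface comes from a state on $Y$, and that a
subfamily of measure $\mu$ consists of curves $\ell$ that bound no disk of weight
at most $d(\ell)$. Assume that these curves have bounded length, pass each point
boundedly often, and have the same $d(\ell)$. Then the difference is at least
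$\gamma\mu$, where $\gamma>0$ depends only on these bounds, on $d(\ell)$, on $k$
and on the weighted triangulation.
\end{lem}

\begin{proof}
First cut along those curves that bound a disk $E$ containing no other uncut
curve. By \eqref{planar}, $w(E)\geq d$. On a component that is not a sphere this
changes $W^k$ by
\begin{equation}\label{prune}
d-w(E)+\max(w(E)+d-k,0)=\max(d-w(E),\,2d-k)\leq0.
\end{equation}
On a sphere we cut one curve at a time. Its two sides have weights $u,v\geq d$,
by induction from \eqref{planar}, and
$(u+d-k)_++(v+d-k)_+\leq(u+v-k)_+$. Repeat this and pass to the limit. Now no
remaining curve bounds a disk.

Write $W^k=-K\chi+w+\int\theta$, where the integral is over compact components,
$\theta=2K-\min(w,k)$ on spheres, and $\theta=K/2$ otherwise. Cut all remaining
curves. Each side of each curve lowers $-K\chi+w$ by $K-d$. This pays for $\theta$
on the new compact component containing that side, if there is one. Indeed, one
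side suffices for a component that is not a sphere, and a new sphere has at least
two sides and contains their caps. This proves the first claim.

For the second claim, choose a definite fraction of the subfamily whose members
are so far apart that any piece meeting two of them has weight at least $k$. Cut
along these first, in the same way. In \eqref{prune} the decrease is bounded
below, because only finitely many weights are less than $k$. For the last curve
on a sphere we use the term $W-W^k$ instead. In the second step every side has a
definite surplus, with one exception: a torus cut along a single curve. There we
gain the old term $\theta=K/2$. Then apply the first claim to the other curves.
\end{proof}

Taking all weights to be zero, we see that cutting and capping does not increase
$c$. Cutting along lines changes neither $\chi$ nor the compact components. The
disks and bands obtained after a move form a subsurface of the old surface, so
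\begin{equation}\label{cmono}
\text{moves and discards do not increase }c.
\end{equation}

Let $e$ be a segment of an edge of a frame. Let $E$ be an embedded cellular disk
with boundary $e\cup e'$, meeting the $1$-skeleton only in $e$. Isotope the faces
off $E$. Then push $e$ across $E$ to $e'$, so that each face at $e$ acquires a copy
of $E$. We call this a \emph{slide}. It does not change the other edges.

A leaf of $E$ with both ends on $e$ is \emph{returning}. Its two ends disappear,
and we say that they are \emph{cancelled}. A leaf with both ends on $e'$ appears
in every face at $e'$. It gives a sphere with two points, a \emph{bead}, which we
discard. So the active points of $e'$ correspond to the active points of $e$ that
were not cancelled. In particular a slide does not increase $W$. We may subdivide
$e'$ at chosen points of $\partial E$. Such a \emph{mark} sorts the points of $e$
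according to where their leaves leave $E$.

If $E$ lies in a $3$-cell, no faces have to be moved off it, and we may slide
back across a parallel copy. We call the result a slide \emph{in place}. It keeps
the edges and their positions, turns the cancelled pairs into beads, and joins
the arcs that ended at each such pair. Every new face contains the old one, so
\begin{equation}\label{inplace}
\parbox{0.8\textwidth}{a slide in place does not increase the weight of a chord
that has no endpoint in the interior of $e$.}
\end{equation}
All these operations act on each component separately. Thus \eqref{inplace} holds
for the whole foam and for any union of components.

Long spirals cannot be removed by a bounded number of slides. The next lemma
removes them by slides that become smaller and smaller.

\begin{lem}\label{cascade}
Let $t$ be an edge that occurs once on the boundary sphere $S$ of a $3$-cell, and
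let $\delta>0$. There are nested partitions of $t$ with mesh tending to $0$, and an
infinite sequence of slides in place, with the following properties.
\begin{enumerate}
\item The sequence consists of finite stages, and stage $m$ slides only segments
of the $m$-th partition.
\item For every state the slides converge to a state.
\item For any union of active components, the remaining points on $t$ have measure
at most $\delta$ plus the measure of the closed leaves of $S$ that originally
met $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Cut $S$ along a segment $J\subset t$, with sides $J^+$ and $J^-$. The leaves
returning to $J^+$ and those returning to $J^-$ have the same measure $u$. Slide
$J$ in place across this disk, cancelling the first kind. Every new leaf of the
first kind passes through a cancelled pair, so $u$ does not increase. After $L$
such slides $u\leq|J|/L$. The leaves from $J^+$ to $J^-$ preserve order, so those
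passing any given position have measure at most $2u$.

Start with the trivial partition. At each stage treat its segments $J$ in turn,
and bisect each after treating it. Take $L$ so large that the leaves which are
returning or pass the midpoint have measure at most $\delta_J$, where
$\sum\delta_J<\delta/4$. The total measure cancelled is finite, so the pairings
converge in measure. The limit is a foam. The number $c$ is continuous under this
convergence, since long curves and large compact components have small measure.

Now cut $S$ along all of $t$. Call a leaf \emph{bad} if its ends lie in different
segments of the current partition. Bisections create bad leaves of total measure
less than $\delta/4$, and cancellations do not increase their measure. A
cancellation either just shortens a leaf of $S$, or splits off a closed leaf that
meets other segments. In the second case two bad leaves merge into one. So the
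measure of the closed leaves meeting $t$ grows by at most $\delta/4$.

In the limit, a leaf that is not bad has both ends at the same position. If they
are on the same side, it arose from bad leaves after its segment was treated;
these contribute nothing in the limit, since the mergers have finite total
measure. Otherwise its ends are the same point, and it closes up to a leaf
meeting $t$ once. This proves the bound.
\end{proof}

We call this sequence a \emph{cascade}. A \emph{word} is a finite sequence of
moves and cascades. All our words are chosen in advance. They may depend on the
current lengths of the edges, but never on the state.

\section{Compressing along a disk}

For a disk $D$ transverse to $\Gamma$ and a closed curve $\ell$ in its interior,
let $D_\ell$ be the subdisk bounded by $\ell$.

\begin{df}
An embedded disk $D$ is \emph{tight} if $w(E)\geq w(D_\ell)$ for every embedded
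disk $E\subset M$ whose boundary is such a curve $\ell$.
\end{df}

Since the $a_e$ are independent, tightness persists under small changes of the
$a_e$. Tightness implies \eqref{planar}, with $d(\ell)=w(D_\ell)$, for the closed
leaves of $D$. Indeed, \eqref{planar} is obvious if some $\ell_i$ encloses
$\ell_0$. Otherwise we cap off $\ell_1,\dots,\ell_j$ by parallel copies of their
subdisks, innermost first, and obtain an embedded disk.

Fix an integer $k\geq4w(D)+4$ and put $n=2k$. We allow $D$ to touch $\Gamma$ from
one side along some segments, which we call its \emph{gate}. They do not count
towards $w(D)$. There are two kinds of gates.
\begin{enumerate}
\item[(a)] $D$ ends in a rectangle that is crossed by segments $e_0,\dots,e_n$ of
$\Gamma$, where $e_0$ is nearest to the end.
\item[(b)] $D$ has a collar that is crossed by one segment $\tau$ of $\Gamma$.
\end{enumerate}
We assume that $D$ lies in $N$ and is triangulated so that $\rho$ is cellular and
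$D\cap Y$ is a subcomplex. The segments of the gate are edges, and the rectangle
or collar has no interior vertices.

An \emph{itinerary} is a closed strip of triangles of $D$ that does not turn back
and is not a proper power. For each itinerary $I$ fix a direction and an initial
edge. For the collar we take $\tau$ as initial edge. Given $\Lambda$, let $t_I$
be the smallest interval on that edge containing the active points whose leaves
follow $I$ for $\Lambda$ turns. A \emph{turnback} is an active arc in a triangle
with both ends on the same edge.

\begin{lem}\label{exit}
Given $\delta>0$ and a bound for the measure of the active points on $D$, there are
$L,\Lambda,B,\eta$ with the following property. Suppose that the turnbacks have
measure at most $\eta$, and consider the intervals $t_I$ for the itineraries of
length at most $L$. Then each interior vertex $p$ is joined to $\partial D$ by an
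embedded chain of at most $B$ chords, none of which ends in the interior of a
$t_I$. The chain consists of intervals $t_I$ for distinct itineraries enclosing
$p$, and of other chords of total active weight at most $\delta$. Here $L$, and
then $\Lambda$, may be taken arbitrarily large.
\end{lem}

\begin{proof}
Parametrize the edges by active measure. Without turnbacks we have an ordinary
measured lamination $\lambda$, determined by its edge weights, and these lie in a
compact set. The closed leaves enclosing $p$ form finitely many annuli. Between
consecutive annuli, and from them to $p$ and $\partial D$, there are chains of
arbitrarily small weight. Otherwise the level sets in the proof of Lemma \ref{cut}
would give further closed leaves enclosing $p$. For large $L$ the annuli longer
than $L$ have total thickness less than $\delta/4$. We cross each of the others
along its initial edge.

Let $\lambda'$ be close to $\lambda$ and let $\Lambda$ be large. Each $t_I$ is
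then either very short or nearly contained in the transversal of an annulus of
$\lambda$. On such a transversal the return map of $\lambda'$ is a translation,
and $t_I$ is the part that does not leave within $\Lambda$ turns. We cross the
annulus by running along $t_I$ and then following a leaf for at most $\Lambda$
turns. The remaining chords are bounded in number, and we move their ends out of
the $t_I$ at a small cost.

By compactness one lower bound for $\Lambda$ works for all $\lambda'$, and $B$ can
be chosen in terms of $\Lambda$. For fixed $\Lambda$ and $B$, the intervals and
the weights of the chords converge to those of a lamination as $\eta\to0$.
\end{proof}

For a state $x$ on $Y$, let $x^D$ be the measured surface obtained by cutting the
active surface along all closed leaves $\ell$ of $D$ and attaching copies of
$D_\ell$. If $D$ is tight, Lemma \ref{surgery} gives $W^k(x^D)\leq W(x)$.

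\begin{prop}\label{compress}
Let $D$ be a tight disk with a gate, let $K\geq k$, and let $\delta>0$. There is a
word from $Y$ to an isotopic copy of $Y$ that takes each state $x$ to a state
$x'$ with
$$W(x')\leq W^k(x^D)-\nu/4+\delta .$$
Here $\nu$ is the measure of those points on the gate that are cancelled by the
word and lie on a leaf of $D$ meeting the gate at least $2k$ times. The same word
satisfies this estimate for all nearby values of the $a_e$.
\end{prop}

\begin{proof}
We use Lemma \ref{exit} with a much smaller value of $\delta$. The number $\eta$
is chosen last, and is small also compared with $1/\Lambda$.

\medskip
\noindent{\bf Step 1: The ball.} Thicken $D$ to a lens $B_D$ whose boundary sphere
$S$ consists of two copies of $D$, with the gate on the top copy. Remove the part
of $Y$ inside $B_D$, and add $S$ together with enough auxiliary cells to obtain a
frame. Map both halves of $S$ to $Y$ by $\rho|_D$. The new surface arises from
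$x^D$ by further cutting and discarding, so $c\leq c(x^D)$.

At the end we discard everything that comes from spheres of $x^D$ with at most $R$
points, for a large $R$. The other spheres have measure $O(1/R)$. So the part of
$x^D$ that we keep has weight at most $W^k(x^D)-Kc(x^D)+O(1/R)$.

\medskip
\noindent{\bf Step 2: The gate.} All slides in this step use disks inside $B_D$,
and we perform them on both halves of $S$. Any strip of triangles can serve as
such a disk, because we can let it descend into $B_D$.

By \emph{straightening} we mean sliding every edge in place across each adjacent
triangle, many times over. Cancelling a turnback creates at most one new one, so
the measure of the turnbacks does not increase. Each pass cancels a definite
fraction of this measure. So a bounded number of passes reduces it to $\eta$.
Straightening does not increase the measure of the closed leaves enclosing a
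vertex.

For a gate of kind (a), straighten, and slide $e_0$ across the part of $D$
containing $e_n$. Up to measure $O(\eta)$, each returning leaf runs straight to
$e_n$, turns around beyond it, and runs straight back. The slide splits it off as
a closed leaf. Now slide $e_1,\dots,e_n$ in turn towards $e_0$, in place. This
cancels $2n$ further points of that leaf.

For a gate of kind (b), do the following for each of the two directions around
the collar. Straighten. Slide $\tau$ backwards once around the collar, and mark
the inner end of the interval of points that complete this turn. Let $\tau'$ be
the part of $\tau$ from $\partial D$ to the mark. Slide $\tau'$ in place across
the disk consisting of $n$ forward turns of the collar, glued along $\tau'$,
followed by $D$ cut along $\tau'$. Up to measure $O(\eta)$, each returning leaf
makes $n$ turns, comes back to the same side of $\tau'$ in the last sheet, and
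makes $n$ turns backwards. These leaves are disjoint, since each is determined by
following any of its points forward. They split off as closed leaves, and $n$
backward slides in place cancel $2n$ further points of each. Then forget the mark.

In both cases we finish by straightening again. Let $g$ be the measure of the
leaves that were split off in one half of $S$. Then $\nu\geq2ng=4kg$. In each
half, the measure of the closed leaves enclosing a given vertex has grown by at
most $2g+O(\eta)$.

\medskip
\noindent{\bf Step 3: Fine spirals.} For each itinerary $I$ of length at most $L$,
slide each current segment of its initial edge across the strip that follows $I$
for $\Lambda$ turns, and mark the two far corners. This cancels measure $O(\eta)$.
It makes each $t_I$ a union of edges, whose number is bounded in terms of $L$.
Apply a cascade to each of these edges, in both halves of $S$.

Except for measure $O(1/\Lambda)+O(\eta)$, a point of such an edge returns to it
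along $I$ without meeting another of these edges. A closed leaf all of whose
points on the edge are of this kind is a periodic orbit of a monotone map, so it
follows $I$ exactly once. By Lemma \ref{cascade} the weight left on $t_I$ is at
most the measure of the closed leaves with itinerary $I$, plus a small error. By
\eqref{inplace} the other chords in Lemma \ref{exit} stay light.

So each vertex $p$ has a chain to $\partial D$ with the following property in
each half of $S$. Its weight is at most the measure of the closed leaves that
enclosed $p$ after Step 2, plus a small error. This remains true if we count only
the components that we keep. The chain has at most $B$ chords, and densities are
at most $1$. After moving its endpoints slightly, we can therefore take it from a
finite list of embedded arcs that does not depend on the state.

\medskip
\noindent{\bf Step 4: Refilling the ball.} Insert a vertical edge in $B_D$ over
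each interior vertex of $D$, and a vertical face over each interior edge. Map
them to $S$ by projecting from a point of a remaining $3$-cell. The frame now
contains a copy of $Y$ again.

For each vertex $p$ and each arc $b$ on its list, slide the vertical edge at $p$
across the vertical disk over $b$. We position this disk so that, along its
boundary, it contains a parallel copy of each face of $S$ crossed by the two
copies of $b$. To arrange this, turn a small rectangle parallel to the face and
stretch it over the face, using different depths for different rectangles. The
disk then contains both copies of the chain. By Lemma \ref{cut}, the measure left
on the vertical edge is at most their total weight. The slides do not change $S$
or the other vertical edges, and later slides can only lower this measure.

Erase the auxiliary cells and discard as announced. Up to a small error, the
vertical edges of $\Gamma$ carry at most the weight of the caps of $x^D$ that we
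keep, plus $4g\,w(D)\leq\nu/4$. On the other hand we save at least $\nu/2$. For a
component that we keep, each cancelled point of the gate saves at least $1$. A
discarded sphere containing points counted by $\nu$ has weight $w\geq2k$, so it
contributed $w-k\geq w/2$ to $W^k(x^D)$. Together with \eqref{cmono} this proves
the estimate.
\end{proof}

\section{The choice of the disks}

Let $F$ be one of the pieces in (T2) of a normal measured lamination, and suppose
that its leaves are not spheres. A \emph{defect} of $F$ is one of the following.
\begin{enumerate}
\item[(a)] An end-compressing monogon: a properly embedded half-plane in the
completed complement of $F$ that ends in a strip between two asymptotic sheets.
We take the strip disjoint from $\Gamma$, so that the weight is finite.
\item[(b)] An embedded disk $D$ that is transverse to $F$ along its boundary,
where $\partial D$ lies in a leaf and bounds no disk of weight at most $w(D)$ in
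that leaf.
\end{enumerate}

\begin{lem}\label{defect}
$F$ has a tight defect whose interior is disjoint from $F$.
\end{lem}

\begin{proof}
Defects exist. For compact leaves this holds because $M$ is small. For a minimal
lamination it follows from (T3). If the complement of $F$ is reducible, then $F$
lies in a ball, and we apply (T3) in $S^3$ instead.

Next we show how to clear a disk $E$ of intersections with $F$. Assume that $E$
is a defect or has its boundary off $F$, and make it vertical in a fibered
neighborhood of $F$. The interior of $E$ meets $F$ in a measured lamination. If
this has a noncompact leaf, take an innermost minimal part. By an Euler
characteristic count one of its complementary regions is a monogon. This is a
defect of weight at most $w(E)$, with only closed leaves inside.

Among closed leaves, the property of bounding a defect in $E$ is open and closed.
Indeed, disks in leaves lift to nearby leaves, and disks of bounded weight and
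perimeter have limits. So if some closed leaf bounds a defect, there is an
innermost one, and we pass to that defect. Now every leaf in the interior is
closed and bounds a disk in $F$ that is no heavier than its subdisk. Replace the
outermost subdisks by parallel copies of these disks, pushed slightly off $F$ in
the order of their nesting. None of them contains the boundary of a defect, by
the definition of a defect. We get an embedded disk whose interior misses $F$.
Thus either there is a defect of weight at most $w(E)$ with interior off $F$, or
$E$ can be moved off $F$, keeping its boundary, without gaining weight.

Let $D$ be a defect of least weight, with interior off $F$. Suppose that $E$ is an
embedded disk with boundary $\ell$ in the interior of $D$ and $w(E)<w(D_\ell)$. By
the above we may assume that $E$ misses $F$, so it meets $D$ in closed curves.
If \eqref{planar} held for all pieces of $E$ between these curves, summing would
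give $w(D_\ell)\leq w(E)$. So it fails for some piece. Capping off this piece as
in the last section gives a disk with interior off $D$ that is lighter than the
subdisk with the same boundary. Exchanging the two gives a lighter defect, which
is a contradiction.
\end{proof}

We say that states $x_j$ on $Y$ \emph{converge} to a normal measured lamination
$G$ if two conditions hold on the boundary of each tetrahedron. The active points
on curves that are not normal have measure tending to $0$, and the measures of
the active normal curves of each type tend to the coordinates of $G$. Parametrize
the edges by active measure. Since arcs do not cross, the pairings in the faces
then converge to those of $G$.

Let $G\neq0$ have no sphere leaves. Choose a piece $F$ of $G$ and a defect $D$ as
in Lemma \ref{defect}. We now give $D$ a gate of the same kind as the defect.

In case (a), lead the strip past $n+1$ distinct segments of $\Gamma$, all on the
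same side, and cut it off afterwards. We do this so far out that the gap contains
no leaves of $G$. In both cases extend $D$ across its boundary leaf by a collar
transverse to $F$. For a minimal lamination the collar is thin and ends on a
boundary leaf. For a product family it has the full thickness, and for a twisted
family half of it.

Push the collar along the leaves into $N$. It consists of rectangles in $H$, which
project to intervals on the edges, and horizontal rectangles in the slabs joining
these intervals. Two such intervals are equal or have disjoint interiors. In case
(a) we treat the far part of the strip, with the collars on both sides, as a
single band. Stretch each horizontal rectangle over its whole face, at its own
level of the slab. Finally move $D$ onto the segments of the gate; in case (b) use
a rectangle nearest to an edge. Up to this last contact these are isotopies of
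$(M,\Gamma)$, so $D$ stays tight.

The ends of these intervals must be vertices of the frame. We produce them by
marks, in a way that is correct for states near $G$. Sliding a segment across a
face and marking it at a vertex $v$ of that face places the mark at the position
paired with $v$, or at the nearer end of the segment if that position lies
outside it. Starting from the vertices of the triangulation, we can so mark the
gaps between the families of arcs in each face and transport them along leaves.
This reaches the gaps at all boundary leaves of $G$.

In a twisted family we also need the midpoint of a fiber. Mark the ends of the
fibers. Attach a bigon to the edge containing the given fiber, and mark on its
free side a grid whose mesh is at most $\delta$ in length. Let $q$ be a mark at
the lower end of the fiber. For each grid point do the following. Transport it to
the part of the fiber above $q$, giving a mark $p$. Transport $p$ around a simple
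one-sided loop of the core, which reflects the fiber, into the segment $[q,p]$.
Take the result as the new $q$, and forget the other new marks. This replaces $q$
by $\max(q,\min(p,\bar p))$, where $\bar p$ is the reflection of $p$. At the end
$q$ is near the midpoint, and we erase the bigon.

Let $\omega_G(\delta)$ be the word that makes these marks and then applies
Proposition \ref{compress}. On every state it raises $W$ by at most $\delta$.

\begin{lem}\label{gain}
Let $K\geq k$. If the states $x_j$ converge to $G$ and $\delta_j\to0$, then the
decrease of $W$ under $\omega_G(\delta_j)$ has positive lower limit. The same is
true if the $x_j$ converge to a lamination in a suitable conical neighborhood of
$G$, which does not depend on $K$.
\end{lem}

\begin{proof}
By \eqref{cmono} it suffices to take $K=k$. Suppose that the decrease tends to $0$.
Then the marking slides cancel measure $o(1)$, so the marks converge to the
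intended positions. The leaves of $G$ in the collar are followed, up to measure
$o(1)$, by leaves of $x_j$ in $D$. Also $\nu\to0$.

\medskip
\noindent{\bf Case (a).} A definite measure of leaves runs from $e_0$ through the
gate, around the monogon, and back to $e_0$. Unless straightening has already
cancelled some of their points on the gate, they are split off in Step 2. Either
way $\nu$ is bounded below, a contradiction.

\medskip
\noindent{\bf Case (b).} Most points of $\tau$ return to $\tau$ after one turn
around the collar, with displacement $o(1)$. Suppose that a definite measure of
them is fixed. They give closed leaves $\ell$ with $d(\ell)=w(D)$. A disk of
weight at most $w(D)$ bounded by such a leaf has one of finitely many
combinatorial types. If one type occurred with definite measure, it would occur
in $G$, and a curve of the collar would bound a disk of weight at most $w(D)$ in
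its leaf. This is impossible, since the curves of the collar, like $\partial D$,
bound defects. So Lemma \ref{surgery} gives a definite decrease.

Hence the fixed points have measure $o(1)$. Almost all other points lie on leaves
that meet $\tau$ at least $2k$ times. Since $\nu\to0$, the whole word cancels only
measure $o(1)$ on $\tau$.

After the first straightening, the return map is a translation by some $s=o(1)$,
up to an error $O(\eta)$. Suppose that $|s|/\eta$ is unbounded. Then $\tau$ is
filled by spirals of total measure about $|s|$. Consider the direction in which
they wind inwards. A leaf that leaves the inner end of $\tau'$ can only get back
to $\tau'$ through the same opening. So Step 2 joins almost all of these spirals
in pairs near their inner ends. A joined pair contains a turnback as long as it
has not been pulled off $\tau$. After straightening, the turnbacks have measure at
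most $\eta$. So most of $\tau$ has been cancelled, a contradiction.

Thus $s=O(\eta)$, and the leaves that pass any given position on $\tau$ between
consecutive returns have measure $O(\eta)$. This remains true throughout Step 2.
Since $\eta\Lambda\to0$, the interval $t_I$ of the collar is almost all of $\tau$.
Step 3 cancels all of it, apart from a small error and the points that are then
fixed. Such a point was fixed at the start, or its first return was cancelled.
Both sets have measure $o(1)$. Again most of $\tau$ has been cancelled, a
contradiction.

\medskip
The argument is invariant under scaling $G$, and the last claim follows by a
diagonal argument.
\end{proof}

\section{Finite generation}\label{sec:main}

\begin{lem}\label{small}
For each $\epsilon>0$ there is a word from $Y$ to an isotopic copy of $Y$ with the
following property. For every $V\in P$, the resulting foam consists of beads,
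vertex links, and other components of total weight less than $\epsilon$.
\end{lem}

\begin{proof}
By (T1), a normal lamination has no sphere leaves exactly when one of its
triangle coordinates vanishes. So the nonzero ones form a projectively compact
set. Cover it by finitely many neighborhoods from Lemma \ref{gain}, belonging to
$G_1,\dots,G_l$. Let $K$ exceed all the corresponding numbers $k$.

We \emph{normalize} a state as follows. For each tetrahedron and each of its six
sides, attach an inner parallel copy of its boundary along that side, apply a
cascade in the inner ball, and erase the copy. Then discard the vertex links.
Suppose that this changes the weights of a bounded sequence of states by $o(1)$,
and that the errors in the cascades tend to $0$. By Lemma \ref{cascade}, all but
$o(1)$ of the points then lie on closed curves meeting each side of each
tetrahedron at most once. So a subsequence converges to a normal lamination $G$.
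It contains no vertex link. Otherwise, since the link is simply connected, most
of the triangles converging to it would close up to active vertex links.

A \emph{round} consists of normalizing and applying $\omega_{G_i}(\delta)$, for
$i=1,\dots,l$ in turn. Each of these steps raises $W$ by at most $\delta$, also
for all nearby values of the $a_e$. Varying one $a_e$ at a time, we see that a
step which lowers $W$ by $u$ changes the measure on each edge by $O(|u|+\delta)$.

Start with all components of $V$ active. Then $W\leq W_0$ for a constant $W_0$.
Fix $\epsilon'>0$. We claim that there is $\kappa>0$ such that, for small
$\delta$, a round lowers $W$ by at least $\kappa$ whenever $W\leq W_0+1$ and
$w\geq\epsilon'$. If not, there is a sequence of counterexamples in which $\delta$
and the change of $W$ in every step tend to $0$. The edge weights then change by
$o(1)$ during the round. So, along a subsequence, the states after each of the $l$
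normalizations converge to the same $G\neq0$. It lies in one of the chosen
neighborhoods, and Lemma \ref{gain} gives a contradiction.

Perform more than $W_0/\kappa+1$ rounds, with total error less than $\epsilon'$.
For each $V$ we have $w<\epsilon'$ at some time. On $Y$ we have $c=O(w)$, so
$W=O(\epsilon')$ from then on. For small $\epsilon'$ the final active weight is
less than $\epsilon$.

The inactive components are spheres. They have boundedly many points, because a
move multiplies the number of points by a bounded factor and slides in place add
none. Slide each side of each tetrahedron in place across the boundary of the
tetrahedron cut along it, and repeat. A component that is neither a bead nor
normal loses two points to a bead in each pass. After boundedly many passes only
beads and normal spheres remain, and these spheres are vertex links by (T1).
\end{proof}

The word in this lemma contains cascades, so it is not yet an isotopy.

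\begin{lem}\label{finite}
For each $\epsilon>0$ there is a finite sequence of moves from $Y$ to an isotopic
copy of $Y$ with the following property. For every $V\in P$ there is a position
$p_e$ on each new edge such that all chords between these positions have weight
less than $\epsilon$ in the resulting foam.
\end{lem}

\begin{proof}
Take the word of Lemma \ref{small} and fix $V$. On each edge choose $p_e$ at the
far end of the points of the vertex links at its initial vertex. No arc of a bead
or of a vertex link separates two of these positions. So, after adjusting
$\epsilon$, the conclusion holds for $V$ and the infinite word.

Truncate each cascade after some stage. We claim that the same positions work
for all $V'$ near $V$ and all sufficiently deep truncations. The lemma then
follows from the compactness of $P$.

To prove the claim we pull the chords back through the word, one step at a time,
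allowing a small error at each step. At a move, Lemma \ref{cut} replaces each
chord by a chain whose weight, for the foam coming from $V$, is almost the same.
For every other foam the weight of the chord is at most that of this chain.

At a cascade we have a fixed finite set of chords. Choose $m$ so large that their
weights for $V$ after stage $m$ are close to the limit, and that moving their
endpoints to vertices of the $m$-th partition changes the weights little in any
foam. By \eqref{inplace}, later stages do not increase the weights of the moved
chords in any foam. So we may ignore all later stages, and pull the moved chords
back through the first $m$ stages as before.

We end with finitely many chords of the original frame. Their weights bound
those of the final chords, up to the allowed errors, for all $V'$ and all deeper
truncations. They are continuous in $V'$, which proves the claim.
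\end{proof}

We can now prove our main result.

\begin{thm}\label{main}
Let $M$ be a closed, connected, oriented, irreducible $3$-manifold that contains
no two-sided incompressible surface. Then $\Sk(M)$ is a finitely generated
$\Z[A,A^{-1}]$-module.
\end{thm}

\begin{proof}
For each corner of each face, attach a parallel copy of the face to $\Gamma$ along
the two sides at that corner, leaving the third side free. The resulting complex
collapses to $\Gamma$. So the boundary $\Sigma$ of its regular neighborhood is
isotopic to $\partial H$. The link of the vertex in this complex is connected, so
$\Sigma$ meets a small ball around the vertex in disks. Hence $\Sigma$ is
triangulated by copies of faces of $Y$, glued along whole edges. Represent the
curves $Z_i$ of Lemma \ref{monomials} by normal curves on $\Sigma$.

Let $\epsilon=1/(8C_0)$. Apply Lemma \ref{finite} with a sufficiently small bound,
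and compose the map $\Sigma\to Y$ with its moves. Given $V$, let each $Z_i$ cross
the edges near the positions $p_e$. By Lemma \ref{cut} we can replace its arcs by
paths of small total $|\cdot|_V$. Inside each face we remove loops and uncross
these paths by exchanging pieces. This gives a simple curve on $\Sigma$, isotopic
to $Z_i$, whose image has $|\cdot|_V<\epsilon$.

By upper semicontinuity, $P$ has a finite closed cover $P_1,\dots,P_b$, whose
interiors still cover, and there are curves $Z_{ij}$ isotopic to $Z_i$ that satisfy
this bound for all $V\in P_j$. Each collapse $\rho$ is a limit of embeddings
isotopic to the identity. Replacing the collapses by such embeddings, we obtain
an embedded copy of $\Sigma$ in $N$, isotopic to $\partial H$ in $M$, for which the
bounds still hold.

Take disjoint thin layers parallel to this surface, one for each $i$. In the
$i$-th layer choose an annulus that meets each level in a curve, and that follows
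$Z_{ij}$ over an interval of levels for each $j$. Let $\pi:P\to\Delta$ be a
partition of unity subordinate to the cover. Given $n_1,\dots,n_m$ and
$q\in\Delta$, choose $n_i$ distinct levels of the $i$-th annulus, continuously in
$q$, such that the $j$-th interval contains $n_iq_j$ of them up to a bounded
error. They form a link $L_q$ isotopic to $Z_1^{n_1}\cdots Z_m^{n_m}$. For $q$ close
enough to $\pi(V)$, all but boundedly many of its components have
$|\cdot|_V<\epsilon$. Hence
$$|L_q|_V\leq\epsilon\sum n_i+C_1,$$
where $C_1$ does not depend on the $n_i$.

By Lemmas \ref{monomials} and \ref{descent},
$$\F_r\subset\F_{r/4+2C_1+8}\qquad\text{for all }r.$$
So $\Sk(M)=\F_r$ for some $r$. By Lemma \ref{monomials} it is spanned by finitely
many links.
\end{proof}

\begin{remark}
The Witten--Reshetikhin--Turaev invariants of links in $M$ satisfy the Kauffman
relations. So for a small manifold the colored Jones invariants of all links, in
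all colors, are combinations of the invariants of finitely many links. The
coefficients are Laurent polynomials that do not depend on the root of unity.
\end{remark}

\section{Example}

The Weber--Seifert dodecahedral space is hyperbolic and non-Haken \cite{BRT}, so
its skein module is finitely generated over $\Z[A,A^{-1}]$.

For infinite families, take a nontrivial knot whose exterior contains no closed
essential surface. Every Dehn filling along a slope that is not a boundary slope
is small, and there are only finitely many boundary slopes \cite{Ha}. So Theorem
\ref{main} applies to all but finitely many surgeries on any such knot.

\section{The dimension of the skein module}

Let $\mathcal X(M)$ be the $SL_2(\C)$-character scheme of $\pi_1(M)$, and let
$X(M)$ be its set of points. Detcherry, Kalfagianni and Sikora
\cite[Theorem 1.1]{DKS1} proved the inequalities below for every closed manifold
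whose skein module is tame. Finitely generated skein modules are tame, so their
result and Theorem \ref{main} give the following.

\begin{thm}\label{dim}
For every small manifold $M$,
$$|X(M)|\ \leq\ \dim_{\Q(A)}\Sk(M)\otimes\Q(A)\ \leq\ \dim_\C\C[\mathcal X(M)].$$
If $\mathcal X(M)$ is reduced, then the dimension of the skein module is the
number of $SL_2(\C)$-characters of $\pi_1(M)$.
\end{thm}

In particular, a closed irreducible manifold whose skein module has larger
dimension than its character ring contains a two-sided incompressible surface.

\end{document}
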